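\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\sph}{\widehat{\mathbb C}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\sC}{\mathsf C}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\avg}{avg}
\title[Semi-commutators and the strong Szeg\H o theorem]
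{Semi-commutators and the strong Szeg\H o theorem for planar weights with rough and disconnected droplets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the asymptotics of traces of semi-commutators, and prove a strong Szeg\H o theorem, for Toeplitz operators on polynomials of degree less than $k$ with weight $e^{-kQ}$ on $\C$. The potential $Q$ is of class $C^{1,1}$ and need not be subharmonic. Its coincidence set is assumed to be the closure of an open set with finitely many components on which $\Delta Q$ is locally bounded away from zero. No regularity of the boundary is required. It follows that the fluctuations of random normal matrices are given by a Gaussian free field plus an independent discrete Gaussian vector, whose quadratic form is the inverse capacitance matrix of the droplet. This extends the theorem of Ameur, Hedenmalm, and Makarov to singular droplets and to any finite configuration of components. For Sobolev symbols, we also solve the Hilbert--Schmidt problem of Hu and Virtanen in this setting. The proofs use no kernel asymptotics. They rest on a Hilbert--Schmidt estimate for Hankel operators that holds for every planar measure.
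\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Setting and problem}
Let $dv$ be Lebesgue measure on $\C$. Fix a real function $Q\in C^{1,1}_{\rm loc}(\C)$ with
\[
 \liminf_{|z|\to\infty}\frac{Q(z)}{\log|z|^2}>1 .
\]
Let $\cH_k\subset L^2(e^{-kQ}dv)$ be the space of polynomials of degree less than $k$, and let $P$ be the orthogonal projection onto it. For bounded $f,g$, the Toeplitz operator, Hankel operator, and semi-commutator on $\cH_k$ are
\[
 T_f=PM_f,\qquad H_f=(I-P)M_f,\qquad
 D_k(f,g)=T_fT_g-T_{fg}=-H_{\overline f}^*H_g .
\]
These operators describe the \emph{random normal matrix ensemble}. This is the random point $(z_1,\dots,z_k)$ with density proportional to $\prod_{i<j}|z_i-z_j|^2\prod_ie^{-kQ(z_i)}$. With $L(f)=\sum_if(z_i)$, the standard determinantal identities read
\begin{equation}\label{eq:dpp}
 \Tr T_f=\E L(f),\qquad -\Tr D_k(f,g)=\Cov(L(f),L(g)),\qquad \det T_{e^f}=\E e^{L(f)} .
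\end{equation}
Covariances are bilinear throughout.

Hu and Virtanen \cite{HV} asked for which $f$ the semi-commutator on Fock space tends to zero in the Hilbert--Schmidt class $\mathcal S_2$ for every bounded $g$. Qin \cite{Qin} solved this problem for uniformly convex weights. In one complex dimension the condition is $|\nabla f|\in L^2$, and the key estimate is $\norm{H_f}_{\mathcal S_2}\le C\norm{\dbar f}_{L^2}$. Qin's argument uses the exponential decay of the reproducing kernel. For the spaces $\cH_k$ this decay fails along the boundary of a compact set, which we now describe.

Let $\check Q$ be the largest subharmonic function with $\check Q\le Q$ and $\check Q\le\log|z|^2+O(1)$ at infinity. Put
\[
 S=\{\check Q=Q\},\qquad d\sigma=\frac1{4\pi}\Delta\check Q\,dv .
\]
We use the following facts from \cite{Be09,HM}. The set $S$ is compact. The function $\check Q$ is of class $C^{1,1}$, is harmonic off $S$, and equals $\log|z|^2+O(1)$ at infinity. The measure $\sigma$ is a probability measure, and
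\begin{equation}\label{eq:lln}
 k^{-1}\E L(f)\longrightarrow\int f\,d\sigma\qquad\text{for bounded continuous }f .
\end{equation}
The support of $\sigma$ is called the droplet.

\begin{problem}\label{problem}
Find the asymptotics of $\Tr D_k(f,g)$ and of $\log\det T_{e^f}-\Tr T_f$ for a droplet of general shape. Decide when $\norm{D_k(f,g)}_{\mathcal S_2}\to0$ for every bounded $g$.
\end{problem}

Rider and Vir\'ag \cite{RV} proved a central limit theorem for $Q=|z|^2$. Test functions supported in the interior of the droplet are treated in \cite{AHM11,Be18}. Ameur, Hedenmalm, and Makarov \cite{AHM15} included the boundary when $Q$ is real analytic and the droplet is connected with smooth real analytic boundary. Lebl\'e and Serfaty \cite{LS} allow any temperature and several components. They require a regular boundary and, for several components, a zero flux condition on the test function.

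Without the flux condition the fluctuations are not Gaussian. Ameur, Charlier, and Cronvall \cite{ACC} found a discrete Gaussian contribution for radial potentials. Ameur and Cronvall \cite{AC} extended this to a class of droplets with a ring-shaped gap. On the real line the corresponding theory is available for any number of intervals \cite{BG,Sh}. To our knowledge, the planar problem was open both for general configurations of components and for general singular boundaries.

\subsection{Main results}
Our assumption on the droplet is the following.
\begin{enumerate}[label=\textup{(H)}]
\item\label{H} $S$ is the closure of an open set $\Omega$ with finitely many components, and $\Delta Q$ has a positive essential infimum on every compact subset of $\Omega$.
\end{enumerate}
The boundary of $\Omega$ may have cusps, corners, or fractal parts, and the components of $\Omega$ may touch. Every bounded nonempty open set with finitely many components occurs for some smooth $Q$, by Example \ref{ex:shape}.

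Symbols are taken from the Sobolev class $\cW=\bigcup_{p>2}W^{1,p}(\sph)$ of the Riemann sphere. Its elements are continuous, and it contains all compactly supported Lipschitz functions. For $f,g\in W^{1,2}(\sph)$, put
\begin{equation}\label{eq:energy}
 \cE(f,g)=\frac1{4\pi}\int_\C\nabla f\cdot\nabla g\,dv=\frac1\pi\int_\C\partial f\,\dbar g\,dv .
\end{equation}
For $f\in\cW$, let $f^S$ be the continuous function that equals $f$ on $S$ and is harmonic on $\sph\setminus S$. Lemma \ref{lem:ext} shows that it exists and belongs to $\cW$.

Let $S_1,\dots,S_m$ be the components of $S$, and fix bounded neighborhoods $U_j\supset S_j$ with disjoint closures. Choose real $\chi_j\in C_c^\infty(\C)$ with $\chi_j=\delta_{ij}$ on $U_i$, and put $\omega_j=\chi_j^S$. The capacitance matrix
\[
 \sC=\bigl(\cE(\omega_i,\omega_j)\bigr)_{1\le i,j\le m-1}
\]
is positive definite, since a combination of $\omega_1,\dots,\omega_{m-1}$ with zero energy is constant and vanishes on $S_m$. Every $f\in\cW$ therefore has a unique decomposition
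\begin{equation}\label{eq:decomp}
 f^S=f^\circ+\sum_{j<m}\lambda_j(f)\,\omega_j,\qquad \cE(f^\circ,\omega_j)=0\quad(1\le j\le m).
\end{equation}
The condition for $j=m$ follows from the others, because $\sum_j\omega_j=1$. For $x\in\R^{m-1}$, let $\Gamma_x$ be the probability distribution on $\Z^{m-1}$ with
\[
 \Gamma_x(\nu)\ \propto\ \exp\bigl(-\tfrac12(\nu-x)\cdot\sC^{-1}(\nu-x)\bigr).
\]
Write $\Sigma(x)$ for its covariance matrix. Finally, let $N_j$ be the number of points $z_i$ in $U_j$, and put $N=(N_1,\dots,N_{m-1})$.

\begin{theorem}\label{thm:main}
Suppose \ref{H} holds. There are points $x_k\in\R^{m-1}$ with
\[
 x_{k+1}-x_k\longrightarrow(\sigma(S_1),\dots,\sigma(S_{m-1}))
\]
such that the following hold as $k\to\infty$, where $X_k$ has distribution $\Gamma_{x_k}$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $f,g\in\cW$,
\[
 -\Tr D_k(f,g)=\cE(f^\circ,g^\circ)+\lambda(f)\cdot\Sigma(x_k)\lambda(g)+o(1).
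\]
\item For real $f\in\cW$,
\[
 \log\det T_{e^f}-\Tr T_f=\tfrac12\cE(f^\circ,f^\circ)+\log\E\,e^{\lambda(f)\cdot(X_k-\E X_k)}+o(1).
\]
\item The total variation distance between the distributions of $N$ and $X_k$ tends to zero.
\end{enumerate}
\end{theorem}

By \eqref{eq:dpp}, part (b) is an asymptotic formula for Laplace transforms. Consider a subsequence along which $x_k$ converges to $x$ modulo $\Z^{m-1}$. Then $L(f)-\E L(f)$ converges in distribution to $G+\lambda(f)\cdot(X-\E X)$. Here $X$ has distribution $\Gamma_x$, and $G$ is an independent centered Gaussian of variance $\cE(f^\circ,f^\circ)$. When $m=1$ the discrete part is absent.

\begin{corollary}\label{cor:connected}
Suppose \ref{H} holds and $S$ is connected. For every real $f\in\cW$, the variable $L(f)-\E L(f)$ converges in distribution to a centered Gaussian of variance $\frac1{4\pi}\int_\C|\nabla f^S|^2dv$.
\end{corollary}

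We center by the exact mean. For regular boundaries, \cite{AHM15,LS} also compute the limit of $\E L(f)-k\int f\,d\sigma$. We do not compute this quantity, nor the difference between $x_k$ and $k(\sigma(S_j))_{j<m}$. The requirement $S=\overline\Omega$ cannot simply be dropped, since a curve in $S\setminus\overline\Omega$ can carry a random number of points with a different distribution \cite{AC}.

The estimate that replaces boundary regularity is a version of Qin's critical estimate with no condition on the weight.

\begin{theorem}\label{thm:universal}
For every $p>2$ there is a constant $C_p$ with the following property. Let $k\ge1$, and let $\mu$ be any positive measure on $\C$ for which $\cH_k$ is a $k$-dimensional subspace of $L^2(\mu)$. Then the Hankel operators from $\cH_k$ to $L^2(\mu)$ satisfy
\[
 \norm{H_f}_{\mathcal S_2}\le C_p\norm{\nabla f}_{L^p(\sph)},\qquad f\in W^{1,p}(\sph).
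\]
\end{theorem}

The estimate fails for $p=2$, by Example \ref{ex:sharp}. Our last result answers the second part of Problem \ref{problem} for symbols in $\cW$.

\begin{theorem}\label{thm:HV}
Suppose \ref{H} holds and $S\setminus\Omega$ has zero area. For $f\in\cW$, the following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\norm{D_k(f,g)}_{\mathcal S_2}\to0$ for every fixed $g\in L^\infty(\C)$.
\item $H_{\overline f}\to0$ in operator norm.
\item $\overline{f^S}$ is holomorphic on $\C\setminus S$.
\end{enumerate}
\end{theorem}

Unlike the class found in \cite{Qin}, this class is not closed under conjugation in general. See Example \ref{ex:ginibre}.

\subsection{Proof strategy and organization}
Multiplication by a linear function moves $\cH_k$ in only one direction. This observation underlies the Berger--Shaw inequality \cite{BS} and the use of recurrence relations for linear statistics \cite{BD}. In Section \ref{sec:universal} we apply it after an arbitrary M\"obius map, in the spirit of Hersch \cite{He}. A covering argument then gives Theorem \ref{thm:universal}.

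With this estimate available, symbols can be approximated in $W^{1,q}$ for any $q>2$. Section \ref{sec:extension} approximates $f^S$ by functions whose Laplacian is compactly supported in $\Omega$. All remaining computations take place away from the boundary.

Section \ref{sec:response} finds the response of the ensemble to such perturbations of the weight. A perturbation with no net charge on any component of $\Omega$ splits into two parts, holomorphic and antiholomorphic outside the droplet, as in \cite{AHM15}. For these parts the Hankel operator has an explicit approximation. A unit charge is handled by comparing $\cH_k$ with $(z-a)\cH_{k-1}$.

In Section \ref{sec:proof}, moving a unit charge between components gives a quasi-periodicity relation for the Laplace transform of $N$. Its only solutions are the discrete Gaussians. Section \ref{sec:quant} proves Theorem \ref{thm:HV}, and Section \ref{sec:examples} contains the examples.

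\section{Notation and preliminaries}
From now on \ref{H} is assumed, except in Theorem \ref{thm:universal} and its proof. Limits are taken as $k\to\infty$ unless another variable is indicated. Constants $c,C>0$ do not depend on $k$, and $\avg_B$ denotes the mean over $B$.

\subsection{Perturbed weights}
Let $\mu$ be as in Theorem \ref{thm:universal}, let $K$ be the reproducing kernel of $\cH_k$ in $L^2(\mu)$, and put $dM=|K(z,w)|^2d\mu(z)d\mu(w)$. Both marginals of $M$ equal $K(z,z)d\mu(z)$. Hence
\begin{equation}\label{eq:HS}
 \norm{H_f}_{\mathcal S_2}^2=\frac12\iint|f(z)-f(w)|^2dM\le\int|f(z)|^2K(z,z)\,d\mu(z).
\end{equation}

Let $h$ be real, continuous on $\C$, and bounded above. We write $\mathbb P_h$ and $\E_h$ for the ensemble with weight $e^{-kQ+h}$. Its density of points is $\rho_h(z)=K(z,z)e^{-kQ(z)+h(z)}$, so that $\E_hL(f)=\int f\rho_h\,dv$. If $(p_j)$ is an orthonormal basis of $\cH_k$ for this weight, the covariance of $L(f)$ and $L(g)$ is
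\[
 \Cov_h(f,g)=\sum_j\langle H_gp_j,H_{\overline f}p_j\rangle .
\]
Put $V_h(f)=\norm{H_f}_{\mathcal S_2}^2$. Then $|\Cov_h(f,g)|^2\le V_h(f)V_h(g)$.

For bounded continuous real $u$, differentiating the probability density gives
\begin{equation}\label{eq:response}
 \E_{h+u}L(f)-\E_hL(f)=\int_0^1\Cov_{h+su}(f,u)\,ds .
\end{equation}
Regarded as a map from $\cH_k$ to $L^2/\cH_k$, the operator $H_f$ is the same for $h$ and $h+u$. Each of the two norms changes by a factor at most $e^{\norm u_\infty/2}$, so
\begin{equation}\label{eq:compare}
 V_h(f)\le e^{2\norm u_\infty}V_{h+u}(f).
\end{equation}

\subsection{Density and $\dbar$ estimates}
The next two lemmas are standard in substance. See \cite{AHM10,Be09}.

\begin{lemma}\label{lem:density}
For $h$ as above, $\rho_h\le Cke^{-k(Q-\check Q)}$. For every neighborhood $U$ of $S$ and all large $k$,
\[
 \int_{\C\setminus U}\rho_h\,dv\le Ce^{-ck}.
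\]
The constants can be chosen uniformly when $\norm h_\infty$ is bounded.
\end{lemma}
\begin{proof}
Let $p\in\cH_k$ have norm one, and let $z\in S$. On $B(z,k^{-1/2})$, the function $kQ$ differs from the real part of a complex affine function by a bounded amount. The submean inequality gives $|p(z)|^2\le Cke^{kQ(z)}$. The function $\log|p|^2-k\check Q$ is subharmonic off $S$ and bounded above. The maximum principle therefore gives $|p|^2\le Cke^{k\check Q}$ everywhere. Taking the supremum over $p$ proves the first bound. The second follows because $Q-\check Q\ge c\log(2+|z|^2)$ off $U$.
\end{proof}

For real $\psi\in C^{1,1}_{\rm loc}(\C)$ and $\eta\in C_c^\infty(\C)$, integration by parts gives
\begin{equation}\label{eq:bochner}
 \int|\partial\eta-\eta\,\partial\psi|^2e^{-\psi}dv=\int\bigl(|\dbar\eta|^2+|\eta|^2\partial\dbar\psi\bigr)e^{-\psi}dv .
\end{equation}
Suppose $\psi$ is subharmonic, $F\in L^2$ has compact support, and $\partial\dbar\psi\ge b>0$ almost everywhere on that support. By \eqref{eq:bochner} and the Hahn--Banach theorem, the equation $\dbar u=F$ has a solution with $\int|u|^2e^{-\psi}\le b^{-1}\int|F|^2e^{-\psi}$. This is H\"ormander's estimate.

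\begin{lemma}\label{lem:dbar}
Let $E\subset U\Subset\Omega$, with $E$ compact and $U$ open. For large $k$ and every $F\in L^2$ supported in $E$, there is a solution of $\dbar u=F$ such that $u=O(|z|^{k-2})$ at infinity and
\begin{align*}
 \int_\C|u|^2(1+|z|^2)e^{-kQ}dv&\le\frac Ck\int|F|^2e^{-kQ}dv,\\
 \int_{\C\setminus U}|u|^2(1+|z|^2)e^{-kQ}dv&\le Ce^{-ck}\int|F|^2e^{-kQ}dv .
\end{align*}
\end{lemma}
\begin{proof}
Choose $\theta\in C_c^\infty(U)$ with $0\le\theta\le1$ and $\theta=1$ on $E$. For small fixed $\varepsilon>0$, the function $\psi=k(\check Q+\varepsilon\theta)$ is subharmonic and satisfies $\partial\dbar\psi\ge ck$ on $U$. H\"ormander's estimate gives
\[
 \int|u|^2e^{-k\check Q}e^{\varepsilon k(1-\theta)}dv\le\frac Ck\int|F|^2e^{-kQ}dv .
\]
Both bounds follow, since $(1+|z|^2)e^{-kQ}\le Ce^{-k\check Q}$ for large $k$. Near infinity $u$ is holomorphic and $|u|^2|z|^{-2k}$ is integrable. This gives the growth bound.
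\end{proof}

\section{A Hilbert--Schmidt estimate for every measure}\label{sec:universal}
Let $\delta(z,w)=|z-w|(1+|z|^2)^{-1/2}(1+|w|^2)^{-1/2}$ be the chordal distance, and let $M$ be the measure in \eqref{eq:HS}.

\begin{lemma}\label{lem:mobius}
Every M\"obius map $\gamma$ satisfies $\iint\delta(\gamma z,\gamma w)^2\,dM\le k/(k+1)$.
\end{lemma}
\begin{proof}
Write $\gamma=l_2/l_1$, where $l_1,l_2$ are linearly independent polynomials of degree at most one. Let $e(z)$ be the orthogonal projection of $\C^2$ onto the line spanned by $(\overline{l_1(z)},\overline{l_2(z)})$. Let $T$ be the compression of multiplication by $e$ to $\cH_k\oplus\cH_k$. Then $T\ge0$ and $\Tr T=k$.

The operator $T$ annihilates $(l_2r,-l_1r)$ for every $r\in\cH_{k-1}$. Its rank is thus at most $k+1$, and the Cauchy--Schwarz inequality gives $\Tr T^2\ge k^2/(k+1)$. On the other hand, $\operatorname{tr}e(z)e(w)=1-\delta(\gamma z,\gamma w)^2$ and $M$ has total mass $k$. Therefore
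\[
 \iint\delta(\gamma z,\gamma w)^2dM=k-\Tr T^2\le\frac k{k+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Put $d\tau=\delta^2\,dM$. Lemma \ref{lem:mobius} shows that $\tau$ has mass at most one. We claim that every chordal ball $B$ of radius $r$ satisfies
\begin{equation}\label{eq:carleson}
 \tau(B\times B)\le25r^2 .
\end{equation}
This is clear for $r\ge1/2$. Otherwise, let $\gamma$ be a rotation of the sphere taking the center of $B$ to $0$, followed by the dilation $z\mapsto z/r$. Then $\gamma(B)\subset\{|z|<2\}$, and $\delta(\gamma z,\gamma w)\ge\delta(z,w)/(5r)$ for $z,w\in B$. Lemma \ref{lem:mobius} gives \eqref{eq:carleson}.

For $z\ne w$, let $B_{z,w}$ be the chordal ball with center $z$ and radius $2\delta(z,w)$. Morrey's inequality on the sphere reads
\[
 R(z,w):=\frac{|f(z)-f(w)|}{\delta(z,w)}\le A_p\bigl(\avg_{B_{z,w}}|\nabla f|^p\bigr)^{1/p}.
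\]
Fix $t>0$, and consider the balls $B_{z,w}$ with $R(z,w)>A_pt$. The Vitali covering lemma gives a disjoint subfamily $(B_i)$, with radii $r_i$, such that each of these balls lies in some $5B_i$. Since $\avg_{B_i}|\nabla f|^p>t^p$, we obtain from \eqref{eq:carleson} that
\[
 \tau\{R>A_pt\}\le\sum_i\tau(5B_i\times5B_i)\le C\sum_ir_i^2\le Ct^{-p}\norm{\nabla f}_{L^p(\sph)}^p .
\]
By \eqref{eq:HS} and $p>2$,
\[
 \norm{H_f}_{\mathcal S_2}^2=\frac12\iint R^2d\tau
 \le C\int_0^\infty t\min\bigl\{1,t^{-p}\norm{\nabla f}_{L^p(\sph)}^p\bigr\}dt
 \le C_p^2\norm{\nabla f}_{L^p(\sph)}^2.\qedhere
\]
\end{proof}

In particular, for $f,g\in\cW$ the covariances $\Cov_h(f,g)$ are bounded uniformly in $k$ and $h$. We may therefore use dominated convergence in \eqref{eq:response}, and we do so without further comment.

\begin{corollary}\label{cor:null}
Let $h\in\cW$ be real.
\begin{enumerate}[label=\textup{(\alph*)}]
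\item If $f\in\cW$ vanishes on $S$, then $V_h(f)\to0$.
\item If $\phi\in L^1(\C)$ has compact support, then $k^{-1}\int\phi\rho_h\,dv\to\int\phi\,d\sigma$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), we may assume that $f$ is real and lies in $W^{1,p}$. The truncations
\begin{equation}\label{eq:trunc}
 f_\varepsilon=\operatorname{sign}(f)\,(|f|-\varepsilon)_+
\end{equation}
vanish near $S$ and tend to $f$ in $W^{1,p}$ as $\varepsilon\to0$. By \eqref{eq:HS} and Lemma \ref{lem:density}, $V_h(f_\varepsilon)\to0$ for each $\varepsilon$. Theorem \ref{thm:universal} bounds $V_h(f-f_\varepsilon)$ uniformly in $k$, and (a) follows.

For smooth $\phi$, equation \eqref{eq:response} gives $\E_hL(\phi)-\E_0L(\phi)=O(1)$. So (b) follows from \eqref{eq:lln}. It extends to integrable $\phi$ because $\rho_h\le Ck$ and $\sigma$ has a bounded density.
\end{proof}

\section{Harmonic extension and approximation}\label{sec:extension}
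Let $\cG_1$ be the space of real $u\in C^\infty(\sph)$ with $\Delta u\in C_c^\infty(\Omega)$. Let $\cG_0$ consist of those $u\in\cG_1$ for which $\Delta u$ has integral zero over each component of $\Omega$.

We use Gehring's lemma in the following form \cite[Chapter V, Proposition 1.1]{Gi}. Let $G\in L^2_{\rm loc}(\C)$ and $F\in L^p_{\rm loc}(\C)$ be nonnegative, with $p>2$. Suppose that every disk $B$ of radius at most $r_0$ satisfies
\begin{equation}\label{eq:gehring}
 (\avg_BG^2)^{1/2}\le A\avg_{4B}G+A(\avg_{4B}F^2)^{1/2}.
\end{equation}
Then there is $q_0\in(2,p]$, depending only on $A$ and $p$, such that every disk $D$ satisfies
\[
 \norm G_{L^{q_0}(D)}\le C\bigl(\norm G_{L^2(2D)}+\norm F_{L^{q_0}(2D)}\bigr).
\]
Here $C$ depends only on $A,p,r_0,D$. Its application below follows the boundary higher integrability argument of \cite{KK}.

\begin{lemma}\label{lem:ext}
Let $f\in\cW$ be real. Then $f^S$ exists, and for some $q>2$ it is a limit in $W^{1,q}(\sph)$ of functions in $\cG_1$. Moreover, $\cE(y,f^S)=0$ whenever $y\in\cW$ vanishes on $S$.
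\end{lemma}
\begin{proof}
Choose increasing compact sets $E_l\subset\Omega$ whose interiors exhaust $\Omega$. We require that $E_l$ meet each component of $\Omega$ in a connected set containing a fixed disk. All components of all the $E_l$ then have diameter greater than some $8r_0>0$.

Let $W_l$ be the closure in $W^{1,2}(\sph)$ of the smooth functions that vanish near $E_l$. By the Poincar\'e inequality, $\cE$ defines an equivalent norm on $W_1$. Let $y_l\in W_l$ be determined by
\begin{equation}\label{eq:weak}
 \cE(y_l,\phi)=\cE(f,\phi),\qquad\phi\in W_l .
\end{equation}
Then $f-y_l$ is harmonic on $\sph\setminus E_l$. The spaces $W_l$ decrease, and $y_l$ is the orthogonal projection of $y_1$ onto $W_l$. Hence $(y_l)$ converges in $W^{1,2}$.

Let $B$ be a disk of radius $r\le r_0$. Put $b=\avg_{4B}y_l$ if $2B\cap E_l=\varnothing$, and put $b=0$ otherwise. Let $\eta\in C_c^\infty(2B)$ equal one on $B$, with $|\nabla\eta|\le C/r$. In both cases $\eta^2(y_l-b)\in W_l$, and \eqref{eq:weak} gives
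\[
 \avg_B|\nabla y_l|^2\le Cr^{-2}\avg_{2B}|y_l-b|^2+C\avg_{2B}|\nabla f|^2 .
\]
In both cases we also have
\begin{equation}\label{eq:poincare}
 \bigl(\avg_{4B}|y_l-b|^2\bigr)^{1/2}\le Cr\avg_{4B}|\nabla y_l| .
\end{equation}
In the first case this is the Sobolev--Poincar\'e inequality. In the second case, $E_l$ meets every circle concentric with $B$ whose radius lies in $(2r,4r)$. Integrating along these circles gives $\avg_{4B\setminus2B}|y|\le Cr\avg_{4B}|\nabla y|$ for smooth $y$ vanishing near $E_l$, and hence for $y=y_l$. Together with the Sobolev--Poincar\'e inequality, this proves \eqref{eq:poincare}.

Thus \eqref{eq:gehring} holds for $G=|\nabla y_l|$ and $F=|\nabla f|$, with $A$ independent of $l$. Near infinity the functions $f-y_l$ are harmonic with bounded energy. It follows that $(y_l)$ is bounded in $W^{1,q_0}(\sph)$. By interpolation it converges in $W^{1,q}(\sph)$ for $2<q<q_0$, and hence uniformly.

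The limit vanishes on $\Omega$, so it vanishes on $S$. Therefore $f-y_l$ converges to a function with the defining properties of $f^S$. Uniqueness follows from the maximum principle.

Convolve $f-y_l$ with a radial mollifier of small radius. By the mean value property, this changes the function only near $E_l$. The result lies in $\cG_1$ and is arbitrarily close to $f-y_l$ in $W^{1,q}$. Finally, $\cE(y,f^S)=0$ is clear when $y$ vanishes near $S$. The general case follows by using \eqref{eq:trunc}.
\end{proof}

For complex $f$, we define $f^S$ by linearity. The last assertion of the lemma and \eqref{eq:decomp} give
\begin{equation}\label{eq:orth}
 \cE(f,g^\circ)=\cE(f^\circ,g^\circ),\qquad (\sC\lambda(f))_j=\cE(f,\omega_j)\quad(j<m).
\end{equation}

\section{The response to interior charges}\label{sec:response}
Let $\cC$ be the set of $g\in\cW$ such that
\[
 \Cov_h(f,g)\longrightarrow\cE(f,g)\qquad\text{for all }f\in\cW\text{ and all real }h\in\cW .
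\]
It is a vector space that contains the constants and is closed under conjugation. By Theorem \ref{thm:universal}, it is closed under convergence in $W^{1,q}$ for each $q>2$. The aim of this section is to show that $g^\circ\in\cC$ for every $g\in\cW$.

\subsection{Neutral perturbations}
\begin{proposition}\label{prop:neutral}
If $g\in C^\infty(\sph)$ and $\dbar g\in C_c^\infty(\Omega)$, then $g\in\cC$. Consequently, $\cG_0\subset\cC$.
\end{proposition}
\begin{proof}
Fix $f$ and $h$, and work in $L^2(w\,dv)$ with $w=e^{-kQ+h}$. Put $\kappa=\partial\dbar Q$, so that $d\sigma=\pi^{-1}\kappa\,dv$ on $\Omega$. The function $\dbar g/\kappa$ is bounded and compactly supported in $\Omega$. Given $\varepsilon>0$, mollifying it gives $\xi\in C_c^\infty(\Omega)$ with
\[
 \norm{\dbar g-\kappa\xi}_{L^2(dv)}\le\varepsilon .
\]
The support of $\xi$ lies in a compact subset of $\Omega$ that does not depend on $\varepsilon$.

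Let $\mathcal D=-\partial+k\partial Q$, and put $Ap=k^{-1}\mathcal D(\xi p)$ for $p\in\cH_k$. Since $\dbar\mathcal D=\mathcal D\dbar+k\kappa$,
\[
 \dbar(gp-Ap)=(\dbar g-\kappa\xi)p-k^{-1}\mathcal D(p\,\dbar\xi).
\]
By \eqref{eq:bochner} with $\psi=kQ$, the last term has squared norm at most $C_\xi k^{-1}\norm p^2$. Let $u$ be the solution given by Lemma \ref{lem:dbar} for this right side. Then $gp-Ap-u$ is entire and $O(|z|^{k-1})$, so it lies in $\cH_k$. Hence
\[
 \norm{H_gp-(I-P)Ap}^2\le\frac Ck\int|\dbar g-\kappa\xi|^2|p|^2w\,dv+\frac{C_\xi}{k^2}\norm p^2 .
\]
Summing over an orthonormal basis $(p_j)$ and using $\rho_h\le Ck$, we obtain
\[
 \norm{H_g-(I-P)A}_{\mathcal S_2}^2\le C\varepsilon^2+C_\xi/k .
\]
Since $\norm{H_{\overline f}}_{\mathcal S_2}$ is bounded, it follows that
\begin{equation}\label{eq:param}
 \Bigl|\Cov_h(f,g)-\sum_j\langle Ap_j,H_{\overline f}p_j\rangle\Bigr|\le C\varepsilon+o(1).
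\end{equation}

We have $\dbar(H_{\overline f}p_j)=p_j\overline{\partial f}$. Integration by parts therefore gives
\[
 \sum_j\langle Ap_j,H_{\overline f}p_j\rangle
 =\frac1k\int\xi\,\partial f\,\rho_h\,dv+\frac1k\sum_j\langle\xi(\partial h)p_j,H_{\overline f}p_j\rangle .
\]
The second term is at most $k^{-1}\bigl(\int|\xi\partial h|^2\rho_h\,dv\bigr)^{1/2}\norm{H_{\overline f}}_{\mathcal S_2}=O(k^{-1/2})$. By Corollary \ref{cor:null}(b), the first term tends to $\pi^{-1}\int\kappa\xi\,\partial f\,dv$. By \eqref{eq:energy}, this is within $C\varepsilon$ of $\cE(f,g)$. Letting $\varepsilon\to0$ in \eqref{eq:param} proves that $g\in\cC$.

Now let $u\in\cG_0$. On a connected open set, a test function with integral zero is the divergence of a smooth compactly supported vector field. Thus $\partial\dbar u=\partial\phi+\dbar\,\overline\phi$ for some $\phi\in C_c^\infty(\Omega)$. Let $g$ be the Cauchy transform of $\phi$, so that $\dbar g=\phi$. Then $u-g-\overline g$ is bounded and harmonic, hence constant. So $u\in\cC$.
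\end{proof}

\subsection{Unit charges}
For $a\in\Omega$, fix $r>0$ with $B(a,3r)\Subset\Omega$, and write $B_a=B(a,3r)$. Fix a smooth positive function $\ell_a$ that equals $|z-a|^2$ outside $B(a,r)$. The function $\beta_a=\frac1{4\pi}\Delta\log\ell_a$ is supported in $B_a$ and has integral one.

\begin{lemma}\label{lem:local}
Let $h\in\cW$ be real, and put $w=e^{-kQ+h}$. Let $\rho'$ be the density of points of the ensemble with $k-1$ points and weight $w\ell_a$. Then
\[
 \int_{\C\setminus B_a}|\rho_h-\rho'|\,dv=O(1/k).
\]
\end{lemma}
\begin{proof}
Put $w_1=w$ and $w_2=w\ell_a/|z-a|^2$, and let
\[
 \mathcal V_1=\cH_k\subset L^2(w_1dv),\qquad\mathcal V_2=(z-a)\cH_{k-1}\subset L^2(w_2dv).
\]
Let $P_1,P_2$ be the corresponding orthogonal projections. The two weights agree outside $B(a,r)$. For bounded $\phi$ vanishing on $B_a$, the traces of $P_1M_\phi$ and $P_2M_\phi$ are $\int\phi\rho_h$ and $\int\phi\rho'$. The compression of $P_1-P_2$ to $L^2(\C\setminus B_a,w\,dv)$ is self-adjoint and has rank at most $2k$. It therefore suffices to show that
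\begin{equation}\label{eq:localgoal}
 \bigl|\norm{P_1F}_{w_1}^2-\norm{P_2F}_{w_2}^2\bigr|\le Ck^{-2}
\end{equation}
for every $F$ of norm one that vanishes on $B_a$.

Fix $i\in\{1,2\}$, and put $q=P_iF$. Let $r<r_1<r_2\le3r$. Choose $\chi\in C_c^\infty(B(a,r_2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(a,r_1)$. Apply Lemma \ref{lem:dbar} to $q\,\dbar\chi/(z-a)$, with a neighborhood of $\operatorname{supp}\chi$ in $B(a,r_2)$ as $U$, and multiply the solution by $z-a$. We obtain $u$ with $\dbar u=q\,\dbar\chi$, $u(a)=0$, and $u=O(|z|^{k-1})$. For both $j=1$ and $j=2$, it satisfies
\begin{equation}\label{eq:ubound}
 \norm u_{w_j}^2\le\frac Ck\int_{B(a,r_2)}|q|^2w_i\,dv,\qquad
 \int_{\C\setminus B(a,r_2)}|u|^2w_j\,dv\le Ce^{-ck}.
\end{equation}
The function $\chi q-u$ belongs to $\mathcal V_i$. Hence
\[
 \langle q,\chi q-u\rangle_{w_i}=\langle F,\chi q-u\rangle_{w_i}=-\langle F,u\rangle_{w_i}=O(e^{-ck}).
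\]
Estimating $\langle q,u\rangle_{w_i}$ by \eqref{eq:ubound}, we find that
\[
 \int_{B(a,r_1)}|q|^2w_i\,dv\le Ck^{-1/2}\int_{B(a,r_2)}|q|^2w_i\,dv+Ce^{-ck}.
\]
Eight applications of this inequality, with radii between $2r$ and $3r$, give
\[
 \int_{B(a,2r)}|q|^2w_i\,dv\le Ck^{-4}.
\]

Now take $r_1=3r/2$ and $r_2=2r$, and put $q^*=(1-\chi)q+u$. This function is entire, vanishes at $a$, and is $O(|z|^{k-1})$. So $q^*\in\mathcal V_1\cap\mathcal V_2$. By \eqref{eq:ubound}, $\norm u_{w_j}=O(k^{-2})$. Therefore
\[
 \norm{q^*}_{w_j}\le\norm q_{w_i}+O(k^{-2}),\qquad
 \langle q^*,F\rangle_{w_j}=\norm q_{w_i}^2+O(k^{-2}).
\]
For either value of $j$, it follows that
\[
 \norm{P_jF}_{w_j}^2\ge2\operatorname{Re}\langle q^*,F\rangle_{w_j}-\norm{q^*}_{w_j}^2\ge\norm{P_iF}_{w_i}^2-Ck^{-2}.
\]
Since $i$ and $j$ are arbitrary, this proves \eqref{eq:localgoal}.
\end{proof}

For $a,b\in\Omega$, put $u_{a,b}=\log\ell_a-\log\ell_b$. This function belongs to $\cG_1$, and
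\begin{equation}\label{eq:dipole}
 \cE(f,u_{a,b})=\int f\,(\beta_b-\beta_a)\,dv,\qquad f\in W^{1,2}(\sph).
\end{equation}

\begin{proposition}\label{prop:unit}
Let $u=u_{a,b}$, let $f\in\cW$, and let $h\in\cW$ be real. Then
\[
 \E_{h+u}L(f)-\E_hL(f)\longrightarrow\cE(f,u).
\]
\end{proposition}
\begin{proof}
Write $f=f_0+f_1$, where $f_0$ vanishes on $B_a\cup B_b$ and $f_1\in\cW$ has compact support in $\Omega$. Apply Lemma \ref{lem:local} to $h$ at the point $a$, and to $h+u$ at the point $b$. The two ensembles with $k-1$ points coincide, because $e^{h+u}\ell_b=e^h\ell_a$. Hence the difference of the means of $L(f_0)$ tends to $0=\cE(f_0,u)$.

For some $p>2$, the function $f_1$ is a $W^{1,p}$ limit of functions in $C_c^\infty(\Omega)$. So $f_1\in\cC$ by Proposition \ref{prop:neutral}. The assertion for $f_1$ now follows from \eqref{eq:response}.
\end{proof}

\subsection{Components that touch}
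The next proof uses Proposition \ref{prop:unit} to move charge between components of $\Omega$ that lie in the same component of $S$.

\begin{proposition}\label{prop:gauss}
For every $g\in\cW$, we have $g^\circ\in\cC$.
\end{proposition}
\begin{proof}
We first show that $u=u_{a,b}$ belongs to $\cC$ when $a$ and $b$ lie in the same $S_j$.

Let $y\in W^{1,2}(\sph)$ be real and $\cE$-orthogonal to $\cG_0$. Every real test function on $\Omega$ with integral zero on each component is the Laplacian of an element of $\cG_0$. Hence $y$ is constant on each component of $\Omega$.

Suppose two components have a common boundary point $z_0$, and $y$ takes the values $c_1$ and $c_2$ on them. Every small circle about $z_0$ meets both components. For almost every small $t$, this gives
\[
 \int_{|z-z_0|=t}|\nabla y|^2|dz|\ge\frac{|c_1-c_2|^2}{2\pi t}.
\]
Since $y$ has finite energy, $c_1=c_2$. The connected set $S_j$ is a finite union of closures of components of $\Omega$. So $y$ is constant on $\Omega\cap S_j$, and $\cE(y,u)=0$ by \eqref{eq:dipole}. Thus $u$ lies in the closure of $\cG_0$ for the seminorm defined by $\cE$.

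Given $\varepsilon>0$, write $u=u_0+e$ with $u_0\in\cG_0$ and $\cE(e,e)\le\varepsilon$. Let $h\in\cW$ be real. By \eqref{eq:response} and Propositions \ref{prop:neutral} and \ref{prop:unit},
\[
 \int_0^1V_{h+su}(e)\,ds=\int_0^1\bigl(\Cov_{h+su}(e,u)-\Cov_{h+su}(e,u_0)\bigr)ds\longrightarrow\cE(e,e).
\]
Now \eqref{eq:compare} gives $\limsup V_h(e)\le e^{2\norm u_\infty}\varepsilon$. Since $u_0\in\cC$ and $\varepsilon$ is arbitrary, we conclude that $u\in\cC$.

For $u\in\cG_1$, we have $\frac1{4\pi}\int_{S_j}\Delta u\,dv=-\cE(u,\omega_j)$. If these numbers vanish for all $j$, then $u$ is an element of $\cG_0$ plus a combination of the functions $u_{a,b}$ just considered. So $u\in\cC$.

Finally, we may assume that $g$ is real. Since $(g^\circ)^S=g^\circ$, Lemma \ref{lem:ext} gives $u_l\in\cG_1$ converging to $g^\circ$ in some $W^{1,q}$ with $q>2$. Then $\cE(u_l,\omega_j)\to0$ as $l\to\infty$. Fix points $a_j\in\Omega\cap S_j$. By \eqref{eq:dipole}, the functions
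\[
 u_l-\sum_{j<m}\cE(u_l,\omega_j)\,u_{a_m,a_j}
\]
are orthogonal to every $\omega_j$. They belong to $\cC$ and converge to $g^\circ$. Hence $g^\circ\in\cC$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
For a vector $s$ with $m-1$ entries, put $\chi_s=\sum_{j<m}s_j\chi_j$. By \eqref{eq:decomp}, every $f\in\cW$ can be written as
\begin{equation}\label{eq:three}
 f=f^\circ+\chi_{\lambda(f)}+y_f,\qquad y_f\in\cW,\quad y_f|_S=0 .
\end{equation}
Proposition \ref{prop:gauss} controls the first term, and Corollary \ref{cor:null} shows that the third is negligible. It remains to study the second, which is absent when $m=1$.

\subsection{The distribution of the particle numbers}
Let $\mathcal A$ be the event that all points lie in $\bigcup_jU_j$. On $\mathcal A$ we have $L(\chi_s)=s\cdot N$. Let $\pi_k$ be the distribution of $N$ under $\mathbb P_0$ conditioned on $\mathcal A$, and put
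\[
 \psi_k(s)=\log\sum_\nu\pi_k(\nu)e^{s\cdot\nu},\qquad s\in\R^{m-1}.
\]
Under $\mathbb P_{\chi_s}$ conditioned on $\mathcal A$, the distribution of $N$ is $\pi_k(\nu)e^{s\cdot\nu-\psi_k(s)}$. By Lemma \ref{lem:density}, $\mathbb P_{\chi_s}(\mathcal A^c)\le Ce^{-ck}$, while $|L(\chi_j)|\le Ck$. Therefore, locally uniformly in $s$,
\begin{equation}\label{eq:psi}
 \E_{\chi_s}L(\chi_j)=\partial_j\psi_k(s)+o(1),\qquad
 \Cov_{\chi_s}(\chi_i,\chi_j)=\partial_i\partial_j\psi_k(s)+o(1).
\end{equation}

Let $h\in\cW$ be real. Apply \eqref{eq:response} along the segment from $\chi_{\lambda(h)}$ to $h$, using \eqref{eq:three}. At every point of the segment, the covariances of $\chi_j$ with $h^\circ$ and with $y_h$ tend to zero. Hence
\begin{equation}\label{eq:reduce}
 \E_hL(\chi_j)=\partial_j\psi_k(\lambda(h))+o(1).
\end{equation}

Let $e_j$ be the $j$th coordinate vector, and let $u=u_{a_m,a_j}$ with $j<m$. By \eqref{eq:dipole} and \eqref{eq:orth}, we have $\lambda(u)=\sC^{-1}e_j$ and $\cE(\chi_i,u)=\delta_{ij}$ for $i<m$. Combining Proposition \ref{prop:unit} for $h=\chi_s$ with \eqref{eq:reduce} gives
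\begin{equation}\label{eq:quasi}
 \nabla\psi_k(s+\sC^{-1}e_j)-\nabla\psi_k(s)\longrightarrow e_j,\qquad s\in\R^{m-1}.
\end{equation}

Let $\mathsf m(x)$ be the mean of $\Gamma_x$. It is the gradient, evaluated at $\sC^{-1}x$, of the strictly convex superlinear function
\[
 b\longmapsto\log\sum_\nu\exp\bigl(b\cdot\nu-\tfrac12\nu\cdot\sC^{-1}\nu\bigr).
\]
So $\mathsf m$ is a homeomorphism of $\R^{m-1}$. It commutes with integer translations, and hence $\mathsf m^{-1}$ is uniformly continuous. We define $x_k$ by
\[
 \mathsf m(x_k)=\nabla\psi_k(0).
\]

\begin{proposition}\label{prop:theta}
The total variation distance between $\pi_k$ and $\Gamma_{x_k}$ tends to zero. Moreover, the function $\psi_k(s)-\log\E e^{s\cdot X_k}$ and all its derivatives tend to zero locally uniformly in $s$.
\end{proposition}
\begin{proof}
Choose $\nu_k\in\Z^{m-1}$ at bounded distance from $\nabla\psi_k(0)$. By \eqref{eq:psi} and Theorem \ref{thm:universal}, the Hessians of $\psi_k$ are locally uniformly bounded. So the functions $\psi_k(s)-\nu_k\cdot s$ are locally uniformly bounded. In other words, every exponential moment of the shifted distributions $\pi_k(\cdot+\nu_k)$ is bounded in $k$.

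Each subsequence therefore has a further subsequence along which the shifted distributions converge in total variation to some $\pi_\infty$. Their logarithmic Laplace transforms converge locally uniformly, with all derivatives, to the corresponding transform $\psi$ of $\pi_\infty$. By \eqref{eq:quasi}, there are constants $c_j$ with
\[
 \psi(s+\sC^{-1}e_j)=\psi(s)+s_j+c_j .
\]
Exponentiating and comparing the coefficients of $e^{s\cdot\nu}$ gives
\[
 \pi_\infty(\nu)\,e^{\nu\cdot\sC^{-1}e_j}=e^{c_j}\,\pi_\infty(\nu-e_j).
\]
Thus $\pi_\infty(\nu)\exp(\frac12\nu\cdot\sC^{-1}\nu)$ is multiplied by a positive constant when $\nu$ is replaced by $\nu+e_j$. It is therefore a constant multiple of $e^{b\cdot\nu}$ for some $b\in\R^{m-1}$. This means that $\pi_\infty=\Gamma_x$ for some $x$.

The means converge, so $x_k-\nu_k\to x$ along the subsequence. Both assertions follow along that subsequence, and hence along the full sequence.
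\end{proof}

\subsection{Traces and determinants}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (c) follows from Proposition \ref{prop:theta}, since $\mathbb P_0(\mathcal A)\to1$.

For (a), expand both symbols by \eqref{eq:three}. Proposition \ref{prop:gauss}, Corollary \ref{cor:null}(a), and \eqref{eq:orth} give
\[
 \Cov_0(f,g)=\cE(f^\circ,g^\circ)+\Cov_0(\chi_{\lambda(f)},\chi_{\lambda(g)})+o(1).
\]
By \eqref{eq:psi} and Proposition \ref{prop:theta}, the second term equals $\lambda(f)\cdot\Sigma(x_k)\lambda(g)+o(1)$.

For (b), equation \eqref{eq:dpp} gives
\[
 \log\det T_{e^f}-\Tr T_f=\int_0^1\bigl(\E_{tf}L(f)-\E_0L(f)\bigr)\,dt .
\]
The integrand is uniformly bounded. Fix $t$, put $\lambda=\lambda(f)$, and split $L(f)$ by \eqref{eq:three}. By \eqref{eq:response}, the contributions of $f^\circ$ and $y_f$ tend to $t\,\cE(f^\circ,f^\circ)$ and $0$. By \eqref{eq:reduce}, the contribution of $\chi_\lambda$ is $\lambda\cdot(\nabla\psi_k(t\lambda)-\nabla\psi_k(0))+o(1)$. Integration in $t$ yields
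\[
 \log\det T_{e^f}-\Tr T_f=\tfrac12\cE(f^\circ,f^\circ)+\psi_k(\lambda)-\lambda\cdot\nabla\psi_k(0)+o(1).
\]
Proposition \ref{prop:theta} now proves (b).

It remains to find the increments of $x_k$. Take $a=a_m$, with $B_a\subset S_m$. By Lemma \ref{lem:local}, for $j<m$ the mean $\E_0L(\chi_j)$ agrees up to $o(1)$ with the mean of $L(\chi_j)$ for $k-1$ points and the weight
\[
 e^{-kQ}\ell_a=e^{-(k-1)Q+h_0},\qquad h_0=\log\ell_a-Q .
\]
The function $h_0$ is continuous and bounded above. Choose a real $h\in\cW$ that equals $h_0$ on $\bigcup_jU_j$. The ensembles for $h_0$ and $h$ agree after conditioning on $\mathcal A$. By Lemma \ref{lem:density}, their means differ by $o(1)$.

Reweighting $\Gamma_x$ by $e^{s\cdot\nu}$ gives $\Gamma_{x+\sC s}$. So \eqref{eq:reduce} and Proposition \ref{prop:theta} imply
\[
 \mathsf m(x_k)=\mathsf m\bigl(x_{k-1}+\sC\lambda(h)\bigr)+o(1).
\]
The function $\log\ell_a-\check Q$ is bounded, is harmonic off $S$, and equals $h$ on $S$. It is therefore $h^S$, and
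\[
 (\sC\lambda(h))_j=\cE(h^S,\omega_j)=\int\omega_j\,(d\sigma-\beta_a\,dv)=\sigma(S_j),\qquad j<m .
\]
The uniform continuity of $\mathsf m^{-1}$ gives $x_k-x_{k-1}\to(\sigma(S_j))_{j<m}$.
\end{proof}

Corollary \ref{cor:connected} follows by applying (b) to $tf$ for all $t\in\R$, since $f^\circ=f^S$ when $m=1$.

\section{Consequences for Toeplitz quantization}\label{sec:quant}
\begin{proof}[Proof of Theorem \ref{thm:HV}]
Put $F=\overline f$. Taking $g=F$ proves that (a) implies (b), because $D_k(f,F)=-H_F^*H_F$.

Assume (b), and let $a\in\C\setminus S$. Let $\beta$ be a smooth probability density, radial about $a$ and supported in a closed disk about $a$ that misses $S$. Put
\[
 r_a(z)=\int\frac{\beta(\zeta)}{z-\zeta}\,dv(\zeta).
\]
Then $\dbar r_a=\pi\beta$, and $r_a=1/(z-a)$ outside the disk. If $p=(z-a)q\in\cH_k$, then $r_ap-q=((z-a)r_a-1)q$ is supported in the disk. Lemma \ref{lem:density} gives $\norm{r_ap-q}\le Ce^{-ck}\norm q$. In particular, $\norm q\le C\norm p$ for large $k$.

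Thus $H_{r_a}$ is exponentially small on a subspace of codimension one, and its trace norm is bounded. By (b),
\begin{equation}\label{eq:ra}
 \Cov_0(\overline{r_a},F)=\Tr H_{r_a}^*H_F\longrightarrow0 .
\end{equation}
By Cauchy's formula, $\chi_j$ is a $C^1$ limit, on a fixed neighborhood of $S$, of linear combinations of the functions $r_a$. Theorem \ref{thm:universal} and Lemma \ref{lem:density} therefore extend \eqref{eq:ra} to give $\Cov_0(\chi_j,F)\to0$.

Theorem \ref{thm:main}(a) now shows that $\Sigma(x_k)\lambda(F)\to0$. The matrix $\Sigma(x)$ is positive definite, continuous, and periodic in $x$. Hence $\lambda(F)=0$, so $F^S=F^\circ$. By \eqref{eq:ra}, Proposition \ref{prop:gauss}, and Corollary \ref{cor:null}(a),
\[
 0=\cE(\overline{r_a},F^S)=\int\beta\,\dbar F^S\,dv=\dbar F^S(a).
\]
The last equality is the mean value property. This proves (c).

Assume (c). For some $q>2$, the function $\dbar F^S$ lies in $L^q$ and vanishes almost everywhere off $\Omega$. Up to a constant, $F^S$ is its Cauchy transform. Approximate $\dbar F^S$ in $L^q$ by test functions on $\Omega$. The Beurling transform is bounded on $L^q$, so $F^S$ is a $W^{1,q}$ limit of smooth functions $G$ with $\dbar G\in C_c^\infty(\Omega)$. Given $\varepsilon>0$, Theorem \ref{thm:universal} and Corollary \ref{cor:null}(a) let us choose such a $G$ with
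\[
 \limsup\norm{H_F-H_G}_{\mathcal S_2}\le\varepsilon .
\]
Lemma \ref{lem:dbar}, applied to $p\,\dbar G$, gives $\norm{H_G}=O(k^{-1/2})$.

Let $g\in L^\infty(\C)$, and let $U$ be a bounded neighborhood of $S$. For $g_0\in C_c^\infty(\C)$, Theorem \ref{thm:universal}, \eqref{eq:HS}, and Lemma \ref{lem:density} give
\[
 \norm{H_g}_{\mathcal S_2}\le O(1)+Ck^{1/2}\norm{g-g_0}_{L^2(U)} .
\]
Since $g_0$ is arbitrary, $\norm{H_g}_{\mathcal S_2}=o(k^{1/2})$. Consequently,
\[
 \norm{D_k(f,g)}_{\mathcal S_2}\le\norm{H_G}\norm{H_g}_{\mathcal S_2}+\norm{H_F-H_G}_{\mathcal S_2}\norm g_\infty\le\varepsilon\norm g_\infty+o(1).
\]
Letting $\varepsilon\to0$ proves (a).
\end{proof}

\section{Examples}\label{sec:examples}
\begin{example}\label{ex:shape}
Let $\Omega$ be any bounded nonempty open set with finitely many components. Choose a smooth probability density $\varrho$ that is positive exactly on $\Omega$. Choose a smooth $\phi\ge0$ that vanishes exactly on $\overline\Omega$ and equals $|z|^2$ for large $|z|$. Put
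\[
 Q(z)=\int\log|z-\zeta|^2\varrho(\zeta)\,dv(\zeta)+\phi(z).
\]
By the maximum principle, $\check Q=Q-\phi$. Thus $S=\overline\Omega$ and $\Delta Q=4\pi\varrho$ on $\Omega$, so \ref{H} holds. For instance, Corollary \ref{cor:connected} applies to a droplet bounded by the Koch snowflake.
\end{example}

\begin{example}
Suppose $m=2$ and the two components are separated by the annulus $r_1<|z|<r_2$, whose boundary circles lie in $S$. Then $\sC^{-1}=2\log(r_2/r_1)$, and $\Gamma_x(\nu)$ is proportional to $(r_1/r_2)^{(\nu-x)^2}$. This is the discrete Gaussian family found for radial potentials in \cite{ACC}.
\end{example}

\begin{example}\label{ex:sharp}
Let $\mu$ be the sum of two unit point masses, and let $k=1$. If $f$ takes the values $0$ and $1$ at the two points, then $\norm{H_f}_{\mathcal S_2}=1/2$. Points have zero capacity, so smooth functions with these values can have arbitrarily small energy. Theorem \ref{thm:universal} therefore fails for $p=2$.
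\end{example}

\begin{example}\label{ex:ginibre}
For $Q=|z|^2$, the set $S$ is the closed unit disk. Let $f\in\cW$ equal $z$ on $S$. Then $f^S=1/\overline z$ off $S$. So $f$ satisfies the conditions of Theorem \ref{thm:HV}, whereas $\overline f$ does not.
\end{example}

\end{document}
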